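\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Uh}{\mathcal{U}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Zn}{\mathcal{Z}_{\mathrm{num}}}
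\newcommand{\one}{\mathbf{1}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\NUM}{\mathrm{NUM}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ch}{\mathrm{ch}}
\begin{document}

\title[Polarized motives of arbitrary rank]{The standard conjecture of Hodge type for polarized motives of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a motive in mixed characteristic and let $q$ be a quadratic form on $M$ which polarizes its Betti realization. We prove that $q$ is positive definite on the algebraic classes of the special fibre, taken modulo numerical equivalence. Ancona proved this in rank two and deduced the standard conjecture of Hodge type for abelian fourfolds. The general case was conjectured by Ancona and Marmora. We assume nothing on the rank, no complex multiplication and no standard conjecture.

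The result follows from a positivity theorem for Andr\'e's motivated classes, valid over every field. The latter also determines the signature of the intersection product on every fourfold over $\Fpb$ satisfying the Tate conjecture for divisors, and bounds it for all fourfolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the Hodge--Riemann relations of a variety in characteristic zero govern the algebraic cycles of its reduction modulo $p$, including the cycles which do not lift. We first recall the problem and what is known about it.

For a smooth projective variety $X$, write $\Zn^n(X)$ for the space of cycles of codimension $n$ with rational coefficients modulo numerical equivalence, and $\rho_n$ for its dimension. The numerical form of Grothendieck's standard conjecture of Hodge type \cite{Gro} reads as follows.

\begin{conj}\label{conj}
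Let $X$ be of dimension $d$, let $L$ be an ample class and let $n\leq d/2$. If $\alpha\in\Zn^n(X)$ is nonzero and $\alpha\cdot L^{d-2n+1}=0$ in $\Zn^{d-n+1}(X)$, then $(-1)^n\alpha^2\cdot L^{d-2n}>0$.
\end{conj}

\subsection*{Earlier work}
The case $n=1$ is the Hodge index theorem. In positive characteristic, Ancona proved the conjecture for abelian fourfolds \cite[Theorem 1.3]{Anc}. His proof reduces it to a statement on polarized motives of rank two in mixed characteristic \cite[Theorem 8.1]{Anc}, which he establishes by computing $p$-adic periods.

Ancona and Marmora conjectured that this statement holds for motives of any rank \cite[Conjecture 3.1]{AM}. For motives with complex multiplication they proved that the number of negative squares is divisible by four \cite[Theorem 3.2]{AM}. The $p$-adic method gave Conjecture \ref{conj} for further abelian varieties \cite{Kos}, among them all powers of abelian threefolds \cite{Agu}. Other methods apply to squares of K3 surfaces \cite{IIK} and to Hermitian varieties \cite{Har}.

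Milne had shown that the Hodge conjecture for CM abelian varieties implies the standard conjecture of Hodge type for all abelian varieties \cite{Mil02}. A proof of that case of the Hodge conjecture was released in 2026 \cite{OAI}, see the report \cite{Mil26}. This settles the case of abelian varieties, also modulo homological equivalence (for fourfolds see also \cite{Bro}). None of these results is used below.

\subsection*{Main results}
Let $\Oh$ be a discrete valuation ring with residue field $k$, whose fraction field $K$ is embedded in $\C$. The ring of integers of a $p$-adic field is an example. Our first theorem is the conjecture of Ancona and Marmora.

\begin{theorem}\label{thm:motive}
Let $M$ be a Chow motive or a homological motive over $\Oh$ with rational coefficients. Let $q:\Sym^2M\to\one$ be a morphism whose Betti realization is a polarization of Hodge structures. Then the quadratic form $q_Z$ induced by $q$ on
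\[V_Z=\Hom_{\NUM(k)_\Q}(\one,M_{|k})\]
is positive definite.
\end{theorem}

The Hodge structures which occur in the Hodge--Riemann relations are kernels of correspondences, and they are not known to be motives. The next statement covers them as well, and it contains the previous one. We identify the $\ell$-adic cohomology of the two fibres by smooth proper base change.

\begin{theorem}\label{thm:transfer}
Let $\mathcal X,\mathcal X'$ be smooth projective $\Oh$-schemes of pure relative dimension, with generic fibres $X,X'$, and let $V=H^{2m}(X(\C),\Q(m))$. Let
\[u:V\longrightarrow H^{2m'}(X'(\C),\Q(m'))\qquad\text{and}\qquad q:V\otimes V\longrightarrow\Q\]
be induced by algebraic cycles on $X\times X'$ and on $X\times X$. Suppose that $q$ restricts to a polarization of $\ker u$. Then every algebraic class $\alpha\in H^{2m}(\mathcal X_{\bar k},\Ql(m))$ with $u(\alpha)=0$ satisfies
\[q(\alpha,\alpha)\geq0,\]
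with equality if and only if $\alpha$ is numerically trivial.
\end{theorem}

To compare $q$ with the usual polarization one has to invert Lefschetz operators, and the inverses are not known to be algebraic. We are therefore led to work with the motivated classes of Andr\'e \cite{And}. Over an algebraically closed field, their intersection numbers form a subring $\mathcal R$ of $\Ql$. An ample class $L$ on $X$ defines a symmetric form $\langle\cdot,\cdot\rangle$ on $H^{2m}(X,\Ql(m))$, which over $\C$ is the usual polarization (see Section \ref{sec:form}). The following is a standard conjecture of Hodge type for motivated classes. No lifting to characteristic zero is involved.

\begin{theorem}\label{thm:motivated}
Over any algebraically closed field, there is a ring homomorphism $\chi$ from $\mathcal R$ to a real closed field such that
\[\chi(\langle v,v\rangle)\geq0\]
for every polarized variety $(X,L)$ and every motivated class $v\in H^{2m}(X,\Ql(m))$. In particular $\langle v,v\rangle\geq 0$ whenever this number is rational.
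\end{theorem}

One consequence is Conjecture \ref{conj} for all varieties satisfying the standard conjecture of Lefschetz type (Corollary \ref{cor:lefschetz}), hence again for abelian fourfolds. Another one extends Ancona's signature formula \cite[Theorem 1.4]{Anc} to fourfolds which are not abelian.

\begin{theorem}\label{thm:fourfolds}
Let $X$ be a connected smooth projective fourfold over $\Fpb$ and let $\tau$ be the dimension of the space of Tate classes in $H^2(X,\Ql(1))$. The signature $(s_+;s_-)$ of the intersection product on $\Zn^2(X)$ satisfies
\[\rho_1-1\leq s_-\leq\tau-1.\]
If $X$ satisfies the Tate conjecture for divisors, the signature is $(\rho_2-\rho_1+1;\rho_1-1)$.
\end{theorem}

\begin{remark}
Two things are not proved here. We obtain definiteness modulo numerical equivalence only; definiteness modulo homological equivalence would amount to the equality of the two relations on the classes concerned. Also, Conjecture \ref{conj} remains open for a general variety, because a numerically primitive cycle is not known to be equivalent to a homologically primitive one. Theorems \ref{thm:motive}--\ref{thm:fourfolds} are unconditional as stated.
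\end{remark}

\subsection*{Idea of the proof}
The source of positivity is the hard Lefschetz theorem for pure perverse sheaves, applied to large tensor powers. Suppose that the cohomology of such a sheaf contains a module resembling the cohomology of a surface which violates the Hodge index theorem. This module is that of $\PP^1\times\PP^1$, with the two rulings complex conjugate to each other. On its $N$-th tensor power a Lefschetz determinant oscillates, and for large $N$ it vanishes at a real ample class. An exterior power turns this into a failure of the hard Lefschetz theorem at rational ample classes, which is impossible.

Next, let $\alpha$ be the primitive component of an algebraic class of middle degree. It need not be algebraic. We construct a module as above in which the sign is that of $\langle\alpha,\alpha\rangle$, and which depends on no other unknown number. Geometrically it comes from a web of hypersurfaces, one member of which contains the given cycle. This construction is suggested by Thomas's nodal hypersurfaces \cite{Tho} and by the height jump of Brosnan and Pearlstein \cite{BP}, although we use none of their results. The passage to tensor powers is in the spirit of Deligne's proof of the Weil conjectures.

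Finally, Cramer's rule shows that a motivated class becomes algebraic after tensoring with a determinant class of positive rational norm. This gives Theorem \ref{thm:motivated}. Any polarization in characteristic zero is a sum of pull-backs of the usual one, and the other theorems follow. No $p$-adic period is computed.

\subsection*{Organisation of the paper}
Section \ref{sec:form} introduces the form $\langle\cdot,\cdot\rangle$ and motivated classes. In Section \ref{sec:real} we extend the hard Lefschetz theorem to certain real classes, and in Section \ref{sec:index} we deduce an index theorem for perverse sheaves. Section \ref{sec:primitive} applies it to primitive components of algebraic classes. Theorem \ref{thm:motivated} is proved in Section \ref{sec:motivated}, and Theorems \ref{thm:motive} and \ref{thm:transfer} in Section \ref{sec:end}. Section \ref{sec:applications} contains Theorem \ref{thm:fourfolds} and other applications.

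\section{Conventions}
\begin{enumerate}
\item A \textbf{variety} is a smooth projective scheme of pure dimension over an algebraically closed field, not necessarily connected. It is \textbf{polarized} if an ample $\Q$-divisor class $L$ is given. A product is polarized by the sum of the pull-backs, and $\PP^1$ by the class of a point.

\item We fix a prime $\ell$ invertible in the base and write $H^*(X)$ for \textbf{cohomology} with coefficients in $\Ql$, extended to $\Qlb$ when perverse sheaves are involved. We trivialize Tate twists and omit them. An \textbf{algebraic class} is the class of a cycle with rational coefficients. Pull-backs are often left out of the notation.

\item A \textbf{polarization} of a Hodge structure $V$ of weight zero is a symmetric morphism $q:V\otimes V\to\Q$ such that $q(x,Cx)>0$ for nonzero real $x$, where $C$ is the Weil operator. It is positive on classes of type $(0,0)$.

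\item A \textbf{pure perverse sheaf} on a projective scheme $T$ over $\Fpb$ is the pull-back of a pure perverse $\Qlb$-sheaf on a model over a finite field. These sheaves are stable under external products and under smooth pull-back with the usual shift. We use three theorems from \cite{BBD}.
\begin{itemize}
\item Hard Lefschetz (5.4.10): if $\Fh$ is pure perverse and $L$ is ample, then $L^j:H^{-j}(T,\Fh)\to H^j(T,\Fh)$ is bijective for $j\geq0$.
\item Decomposition (5.4.4 and 5.4.5): if $W$ is a variety and $f:W\to T$ a morphism, then $Rf_*\Qlb\cong\bigoplus_i\Fh_i[-i]$ with $\Fh_i$ pure perverse.
\item Artin vanishing (4.1.1): a perverse sheaf on an affine scheme has no cohomology in positive degree.
\end{itemize}
\end{enumerate}

\section{The Hodge form and motivated classes}\label{sec:form}
This section fixes the normalization of the form $\langle\cdot,\cdot\rangle$. It is chosen so as to be multiplicative.

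Let $(X,L)$ be a polarized variety of dimension $d$. By the hard Lefschetz theorem, $H^*(X)$ is a representation of $\SL_2$ in which $H^j$ has weight $j-d$ and $L$ is the raising operator. For a product of varieties it is the tensor product representation. The Weyl element $w\in\SL_2$ acts as follows: if $x$ is primitive of degree $d-r$, then
\begin{equation}\label{eq:weyl}
w\Bigl(\frac{L^ix}{i!}\Bigr)=(-1)^i\frac{L^{r-i}x}{(r-i)!},\qquad 0\leq i\leq r.
\end{equation}

\begin{definition}
The \emph{Hodge form} on $H^{2m}(X)$ is $\langle x,y\rangle=(-1)^m\int_Xx\cdot wy$. Classes of different even degrees are declared orthogonal. We call $\langle x,x\rangle$ the \emph{norm} of $x$.
\end{definition}

This form is symmetric, and the isotypic components under $\SL_2$ are mutually orthogonal. If $x,y$ are primitive of degree $2m=d-r$, then
\begin{equation}\label{eq:string}
\langle x,y\rangle=\frac{(-1)^m}{r!}\int_XxyL^r,\qquad
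\Bigl\langle\frac{L^ix}{i!},\frac{L^iy}{i!}\Bigr\rangle=\binom ri\langle x,y\rangle.
\end{equation}
For classes of even degree on two varieties,
\begin{equation}\label{eq:mult}
\langle x\otimes x',y\otimes y'\rangle=\langle x,y\rangle\langle x',y'\rangle.
\end{equation}
In particular the monomials in the point classes of the factors form an orthonormal basis of $H^*((\PP^1)^s)$. Over $\C$, the Hodge--Riemann relations say that the Hodge form is a polarization of $H^{2m}(X(\C),\Q(m))$.

\begin{definition}\label{def:motivated}
The \emph{motivated classes} form the smallest family of $\Q$-subspaces of the groups $H^{2m}(X)$, for all $X$ and $m$, which contains the algebraic classes and is stable under pull-back, push-forward, cup product and the inverses of the isomorphisms
\[L^{d-2m}:H^{2m}(X)\longrightarrow H^{2d-2m}(X)\qquad(L\text{ ample},\ 2m\leq d).\]
We write $\mathcal R\subset\Ql$ for the ring of motivated classes on a point.
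\end{definition}

This family contains the classes introduced in \cite{And}. It is stable under algebraic correspondences and under multiplication by $\mathcal R$.

The Lefschetz components of a motivated class $x\in H^{2m}(X)$ are motivated. Indeed, if $2m>d$, then $x=L^{2m-d}y$ with $y$ motivated. If $2m\leq d$, the class $y=(L^{d-2m+2})^{-1}L^{d-2m+1}x$ is motivated and $x-Ly$ is primitive. One concludes by induction on $m$. It follows that $w$ and $w^{-1}$ preserve motivated classes, and that the Hodge form takes values in $\mathcal R$ on them.

\section{Hard Lefschetz for real classes}\label{sec:real}
In Sections \ref{sec:real}--\ref{sec:primitive} the base field is $\Fpb$. Here $T$ is a projective scheme and $\Fh$ is a pure perverse sheaf on $T$. We show that the hard Lefschetz theorem persists for real ample classes on submodules defined over $\Q$. The first lemma is the argument of Bloch and Gieseker \cite{BG}.

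\begin{lemma}\label{lem:mixed}
If $L_1,\dots,L_r$ are ample $\Q$-divisors, the product $L_1\cdots L_r$ is injective on $H^{-r}(T,\Fh)$.
\end{lemma}
\begin{proof}
We may assume that $r\geq1$ and that the $L_i$ are line bundles. Let $\pi:P\to T$ be the bundle of rank one quotients of $\bigoplus L_i$. Its tautological class $\xi$ is ample and satisfies $\prod(\xi-L_i)=0$. Write this relation as $\xi Q(\xi)=\pm L_1\cdots L_r$, with $Q$ monic of degree $r-1$.

Let $x\in H^{-r}(T,\Fh)$ be killed by $L_1\cdots L_r$. Then $Q(\xi)x$ is an element of $H^{-1}(P,\pi^*\Fh[r-1])$ killed by $\xi$, so it vanishes by hard Lefschetz. The projective bundle formula gives $x=0$.
\end{proof}

\begin{proposition}\label{prop:real}
Let $L_0,L_1$ be ample $\Q$-divisors on $T$. Let $V\subset H^*(T,\Fh)$ be a graded $\Q$-subspace, stable under $L_0$ and $L_1$, such that $V\otimes_\Q\Qlb\to H^*(T,\Fh)$ is injective. Suppose that $V$ is concentrated in odd degrees and that $\dim V^j=\dim V^{-j}$ for all $j$. Then, for every real number $s\in[0,1]$, the operator $L=(1-s)L_0+sL_1$ is injective on $V^{-1}\otimes_\Q\R$.
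\end{proposition}
\begin{proof}
Assume $V\neq0$ and put $b=\dim V^{<0}=\dim V^{>0}$ and $D=\sum_{j>0}j\dim V^j$. By the K\"unneth formula, the alternating tensors give an inclusion
\[\textstyle\bigwedge^bV\subset H^*(T^b,\Fh^{\boxtimes b}).\]
A divisor on $T$ acts on $\bigwedge^bV$ as a derivation. This is the action of the sum of its $b$ pull-backs to $T^b$, which is ample if the divisor is. The parts of $\bigwedge^bV$ of degree $-D$ and $D$ are the lines $\det V^{<0}$ and $\det V^{>0}$. Choose generators $u$ and $u'$ and write
\[L_0^{D-j}L_1^j\,u=a_ju',\qquad a_j\in\Q.\]

By Lemma \ref{lem:mixed} no $a_j$ vanishes. If $a_j$ and $a_{j+1}$ had opposite signs, then $(1-t)a_j+ta_{j+1}=0$ for some rational $t\in(0,1)$. The product $L_0^{D-j-1}L_1^j((1-t)L_0+tL_1)$ would kill $u$, against the same lemma. So all the $a_j$ have the same sign, and the binomial formula gives $L^Du\neq0$.

Now $\exp(L)$ acts on $\bigwedge^bV_\R$ as the exterior power of its action on $V_\R$. Hence $L^Du\neq0$ says that the block $V_\R^{<0}\to V_\R^{>0}$ of $\exp(L)$ is invertible. Decompose $V_\R$ into homogeneous Jordan strings for $L$. The block respects this decomposition, so each string has as many vectors of negative degree as of positive degree. In particular no string ends in degree $-1$.
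\end{proof}

\section{An index theorem for perverse sheaves}\label{sec:index}
The next statement is where a sign first appears. For the constant sheaf on a surface it is the Hodge index inequality.

\begin{theorem}\label{thm:index}
Let $\Fh$ be a pure perverse sheaf on a projective scheme $T$. Let $A,B$ be $\Q$-divisors on $T$, with $A$ ample. Suppose that a nonzero class $v\in H^{-2}(T,\Fh)$ and a rational number $c$ satisfy
\[ABv=0,\qquad B^2v=cA^2v.\]
Then $c\leq0$.
\end{theorem}
\begin{proof}
Suppose that $c>0$. After rescaling we may assume that $B$ is a line bundle. By hard Lefschetz $A^2v\neq0$, so the classes $v,Av,Bv,A^2v$ are linearly independent over $\Qlb$. Their $\Q$-span $U$ is a module isomorphic to $\Q[A,B]/(AB,B^2-cA^2)$. Over $\C$ we have
\[U_\C\cong\C[x,y]/(x^2,y^2),\qquad A=x+y,\qquad B=i\sqrt c\,(x-y).\]

Fix $N\geq1$ and let $A,B,x,y$ also denote the sums of the corresponding operators on the $N$ factors of $U_\C^{\otimes N}$. Put $u=v^{\otimes N}$, which has degree $-2N$. The vectors $x^ay^bu$ with $0\leq a,b\leq N$ are linearly independent, and $x^{N+1}u=y^{N+1}u=0$. Set
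\[\vartheta=\frac{\pi}{2N+2},\qquad t=\frac{\tan\vartheta}{\sqrt c}.\]
Then
\[\cos^2\vartheta\,(A^2-t^2B^2)=(x+e^{2i\vartheta}y)(x+e^{-2i\vartheta}y).\]
The two linear factors are distinct, and each divides $x^{N+1}-(-1)^Ny^{N+1}$. The quotient of this polynomial by their product is a nonzero form $G(x,y)$ of degree $N-1$. Thus $z=G(x,y)u$ is a nonzero vector of degree $-2$ such that
\begin{equation}\label{eq:kernel}
(A^2-t^2B^2)z=0.
\end{equation}

Consider the $\PP^1$-bundle $f:P=\PP(B\oplus B^{-1})\to T^N$. Its tautological class $\xi$ satisfies $\xi^2=B^2$. Choose a rational $t_0>0$ such that $A\pm t_0B$ are ample on $T$. Then $A+t'\xi$ is ample on $P$ for every rational $t'\in(0,t_0]$, whatever the value of $N$. The subspace
\[V=U^{\otimes N}\oplus\xi U^{\otimes N}\subset H^*(P,f^*\Fh^{\boxtimes N}[1])\]
is stable under $A$ and $\xi$, and satisfies the hypotheses of Proposition \ref{prop:real}.

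Take $N$ so large that $t<t_0$. Then $A+t\xi$ lies on a segment joining two rational ample classes, so it is injective on $V_\R^{-1}$, hence on $V_\C^{-1}$. But $(A-t\xi)z$ is a nonzero element of $V_\C^{-1}$, and $A+t\xi$ kills it by \eqref{eq:kernel}. This is a contradiction.
\end{proof}

\section{Primitive components of algebraic classes}\label{sec:primitive}
The aim of this section is the following proposition. It matters that the class $\alpha$ in it is not assumed to be algebraic.

\begin{proposition}\label{prop:primitive}
Let $(X,L)$ be a connected polarized variety of dimension $2n\geq2$. Let $\gamma\in H^{2n}(X)$ be algebraic and let $\alpha$ be its primitive component. Then $\langle\alpha,\alpha\rangle=(-1)^n\int_X\alpha^2$ is not a negative rational number.
\end{proposition}

We need two lemmas. The first is Kleiman's smoothing of cycles \cite{Kle69}, in the form that we use. The second is a version of the descent lemma of Hodge theory \cite{CKS}.

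\begin{lemma}\label{lem:smooth}
There is a smooth connected subvariety $Z\subset X$ of dimension $n$ whose class is $a\gamma+a'L^n$, with $a,a'\in\Q$ and $a\neq0$.
\end{lemma}
\begin{proof}
We may assume that $L$ is very ample. The Chern character is onto the rational Chow ring, so there are vector bundles $\Uh,\Uh'$ such that $\ch(\Uh)-\ch(\Uh')$ is a positive multiple of $\gamma$. Let $\Uh''$ be the kernel of a surjection $(L^{-j})^{\oplus r}\to\Uh'$ with $r\geq n$. Put $\Eh=(\Uh\oplus\Uh'')\otimes L^{j'}$, with $j'$ so large that $\Eh\otimes L^{-1}$ is globally generated. This bundle has rank $r$, and $\ch_i(\Eh)\in\Q L^i$ for $i<n$. Newton's formulas give $c_n(\Eh)=a\gamma+a'L^n$ with $a\neq0$.

Let $Z\subset X\times\PP^{r-n}$ be the zero scheme of a general section of $\Eh\boxtimes\Oh(1)$. This bundle is the product of a globally generated bundle and a very ample line bundle, so its sections generate its $1$-jets. A dimension count shows that $Z$ is smooth of dimension $n$.

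The scheme $Z$ is nonempty and connected by Sommese's argument \cite[Theorem 7.1.1]{Laz}, which works in any characteristic. Indeed, over the complement $Y$ of $Z$ there is an $\mathbb A^{r-1}$-bundle whose total space is affine, namely the complement of an ample divisor in the projectivization of $\Eh\boxtimes\Oh(1)$. Artin vanishing and duality give $H^i_c(Y)=0$ for $i\leq n$, hence $H^0(Z)=\Ql$.

The section is a general map $\Oh_X^{r-n+1}\to\Eh$, and the fibres of $Z\to X$ are the projectivized kernels. A kernel of dimension at least two occurs in codimension $2n+2$, so it does not occur. Thus $Z\to X$ is a closed immersion. The class of its image is the push-forward of $c_r(\Eh\boxtimes\Oh(1))$, which is $c_n(\Eh)$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $P$ be a variety and let $\omega$ be a globally generated line bundle on $P$. For a general divisor $D\in|\omega|$, every class $x\in H^*(P)$ with $\omega x=0$ restricts to zero on $D$.
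\end{lemma}
\begin{proof}
Let $f:P\to\PP^N$ be the morphism defined by $\omega$. By the decomposition theorem and proper base change, it suffices to treat a nonzero class $x\in H^j(\PP^N,\Fh)$, with $\Fh$ pure perverse, which is killed by the hyperplane class. Hard Lefschetz forces $j\geq0$.

Let $\iota:\Pi\to\PP^N$ be a general hyperplane. The natural map $\iota^*\Fh\to\iota^!\Fh[2]$ is an isomorphism. This holds for the universal hyperplane, which is smooth over $\PP^N$, and hence for a general one by generic base change \cite[Finitude, 1.9]{SGA}. Multiplication by the hyperplane class is then the composite
\[H^j(\PP^N,\Fh)\longrightarrow H^j(\Pi,\iota^*\Fh)\cong H^{j+2}(\Pi,\iota^!\Fh)\longrightarrow H^{j+2}(\PP^N,\Fh).\]
The kernel of the last map is a quotient of $H^{j+1}(\PP^N\setminus\Pi,\Fh)$, which is zero by Artin vanishing. So $\iota^*x=0$.
\end{proof}

\begin{construction}\label{construction}
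Take $Z$ as in Lemma \ref{lem:smooth} and let $N$ be its normal bundle. We replace $L$ by a large multiple, so that $L$ and $\mathcal I_Z\otimes L$ are globally generated and the integer
\[\nu=\int_Zc_n(N^\vee\otimes L)\]
is positive. We also multiply $\gamma$ and $\alpha$ by $a$. Neither change affects Proposition \ref{prop:primitive}. We now have
\[[Z]=\alpha+Ly,\qquad L\alpha=0,\qquad y\in H^{2n-2}(X).\]

Let $T$ be the blow-up of $\PP^3$ at a point and let $E\subset T$ be the exceptional divisor. Write $h$ for the pull-back of the hyperplane class, $e$ for the class of $E$ and $g=h-e$. Then $g$ and $h$ are globally generated, $g+h$ is ample, and
\[he=0,\qquad g^2=h^2+e^2,\qquad g^3=0,\qquad h^3=g^2h=g^2e=\pt,\]
where $\pt$ is the class of a point of $T$.

Let $P$ be the blow-up of $X\times T$ along $Z\times E$, with exceptional divisor $j:F\to P$. Put
\[\omega=L+h-F.\]
This class is globally generated. Indeed, the ideal of $Z\times E$ is $\mathcal I_Z+\mathcal I_E$, and both summands are globally generated after twisting by $L+h$.

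Let $\xi=-F|_F$. Since $h|_F=0$, we have $\omega|_F=\xi+L$. Divide the polynomial $R(\xi)=\sum_{i=0}^nc_{n-i}(N)\xi^i$ by $\xi+L$. The remainder is $R(-L)=c_n(N\otimes L^{-1})$, so
\begin{equation}\label{eq:division}
R(\xi)=(\xi+L)Q(\xi)+(-1)^n\nu\,[z],
\end{equation}
where $[z]$ is the class of a point of the connected variety $Z$. Finally put
\[c=-\frac{\langle\alpha,\alpha\rangle}{\nu},\qquad\theta=j_*Q(\xi),\qquad v=\alpha+c\,(\theta-ey)\in H^{2n}(P).\]
\end{construction}

\begin{lemma}\label{lem:relations}
We have $\omega\,(e^2-ch^2)\,v=0$ and $\int_P\omega h^2v^2=\int_X\alpha^2$.
\end{lemma}
\begin{proof}
Since $h$ kills $\theta$, $e$ and $F$, and since $L\alpha=0$, we have $hv=h\alpha$ and
\begin{equation}\label{eq:hsquare}
\omega h^2v=\alpha\cdot\pt.
\end{equation}
This gives the second formula.

For the first one we compute $\omega g^2v$ term by term. Let $\phi=j_*(g^2[z])$ be the class of a fibre of $F\to Z\times E$, and let $s=\int_X\alpha^2=\int_Z\alpha$. Then $\alpha|_Z=s[z]$, hence
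\[\omega g^2\alpha=\alpha\cdot\pt-s\phi.\]
The normal bundle of $Z\times E$ is the sum of $N$ and of a line bundle of class $-g$, and $g^3=0$. Therefore $g^2R(\xi)$ is the product of $g^2$ with the top Chern class of the excess bundle on $F$. The key formula \cite[Proposition 6.7(a)]{Ful} gives $j_*(g^2R(\xi))=[Z]\cdot\pt$. By \eqref{eq:division},
\[\omega g^2\theta=j_*\bigl(g^2(\xi+L)Q(\xi)\bigr)=[Z]\cdot\pt-(-1)^n\nu\phi.\]
Lastly $g^2e=\pt$ is killed by $h$ and by $F$, so
\[\omega g^2ey=Ly\cdot\pt.\]
As $(-1)^nc\nu=-s$, the terms in $\phi$ cancel and we obtain
\[\omega g^2v=(\alpha+c[Z]-cLy)\cdot\pt=(1+c)\,\alpha\cdot\pt.\]
We conclude by comparing with \eqref{eq:hsquare}, since $g^2=h^2+e^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:primitive}]
Suppose that $\langle\alpha,\alpha\rangle$ is a negative rational number, so that $c$ is a positive rational number. Let $D\in|\omega|$ be general. By Lemmas \ref{lem:descent} and \ref{lem:relations}, the class $(e^2-ch^2)v$ vanishes on $D$, and $h^2v^2$ has nonzero degree on some irreducible component of $D$. Let $W$ be a smooth projective alteration of this component \cite{dJ}. It has dimension $2n+2$ and maps to $T$. In $H^*(W)$ we have
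\begin{equation}\label{eq:onW}
hev=0,\qquad e^2v=ch^2v,\qquad\int_Wh^2v^2\neq0.
\end{equation}

These relations show that the span $U$ of $v,hv,ev,h^2v$ is a $\Qlb[h,e]$-submodule of dimension four on which the Poincar\'e pairing is nondegenerate. Taking its orthogonal complement, we see that $U$ is a direct summand of the graded module $H^*(W)$.

By the decomposition theorem, $H^*(W)$ is a direct sum of shifts of modules $H^*(T,\Fh_i)$ with $\Fh_i$ pure perverse. The identity of $U$ is then a sum of graded endomorphisms, each factoring through one of these modules. Every such endomorphism is a scalar, because $U$ is generated by $v$. So one of them is invertible, and a shift of $U$ is a direct summand of some $H^*(T,\Fh)$. This summand inherits the hard Lefschetz property, which places its generator in degree $-2$.

We have found a nonzero $v\in H^{-2}(T,\Fh)$ with $hev=0$ and $e^2v=ch^2v$. Put $A=2h-e$, which is ample, and $B=ch+2e$. Then
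\[ABv=0,\qquad A^2v=(4+c)h^2v,\qquad B^2v=c(4+c)h^2v.\]
Theorem \ref{thm:index} gives $c\leq0$, a contradiction.
\end{proof}

\section{Positivity for motivated classes}\label{sec:motivated}
We now prove Theorem \ref{thm:motivated}. We first pass from primitive components to arbitrary algebraic classes, and then from algebraic classes to motivated ones.

\begin{lemma}\label{lem:algebraic}
Over $\Fpb$, the norm of an algebraic class $\gamma\in H^{2m}(X)$ is not a negative rational number.
\end{lemma}
\begin{proof}
We first reduce to connected $X$. Let $X_i$ be the components of $X$ and $\gamma_i$ the restrictions of $\gamma$. The norm of $1\in H^0(X_i)$ is a positive rational number $a_i$. By the four-square theorem, for large $s$ there are pairwise orthogonal algebraic classes $\sigma_i\in H^2((\PP^1)^s)$ of norm $\prod_{j\neq i}a_j^{-1}$. By \eqref{eq:mult}, the class $\sum\gamma_i\sigma_i$ on $\prod X_i\times(\PP^1)^s$ has the same norm as $\gamma$.

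Let then $X$ be connected of dimension $d$, and let $\mu=2m-d$ be the weight of $\gamma$. Write $\gamma=\sum\gamma_r$, where $\gamma_r$ lies in the isotypic component of the irreducible representation $S_r$ of $\SL_2$ of dimension $r+1$. Here $|\mu|\leq r\leq d$ and $r\equiv d\bmod 2$.

Choose $s\equiv d\bmod2$ so large that each of these $S_r$ occurs at least four times in $H^*((\PP^1)^s)$. A positive definite rational form in at least four variables represents every positive rational number \cite[IV.3]{Ser}. So there are algebraic classes $\sigma_r$ on $(\PP^1)^s$, of weight $-\mu$ and of type $S_r$, with $\langle\sigma_r,\sigma_r\rangle=r+1$.

The algebraic class $\gamma\otimes\sum\sigma_r$ has middle degree on $X\times(\PP^1)^s$. Its primitive component $\alpha$ is its projection to the $\SL_2$-invariants, to which only the terms $\gamma_r\otimes\sigma_r$ contribute. Give $S_r$ the positive definite form \eqref{eq:string}. In a real orthonormal basis of weight vectors $\epsilon_\lambda$, the invariants of $S_r\otimes S_r$ are spanned by a vector $\sum_\lambda\pm\epsilon_\lambda\otimes\epsilon_{-\lambda}$ with $r+1$ terms. So projecting a product of two vectors of opposite weights divides its norm by $r+1$. The form on the copy of $S_r$ generated by a nonzero $\gamma_r$ is a scalar multiple of this standard one. Hence
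\[\langle\alpha,\alpha\rangle=\sum_r\frac{\langle\gamma_r,\gamma_r\rangle\langle\sigma_r,\sigma_r\rangle}{r+1}=\langle\gamma,\gamma\rangle,\]
and Proposition \ref{prop:primitive} applies.
\end{proof}

Call \emph{denominator} an algebraic class, on some polarized variety, whose norm is a positive rational number. By \eqref{eq:mult}, a tensor product of denominators is a denominator.

\begin{lemma}\label{lem:cramer}
Over $\Fpb$, for every motivated class $v$ there is a denominator $t$ such that $v\otimes t$ is algebraic.
\end{lemma}
\begin{proof}
The classes with this property include the algebraic ones. They are stable under rational linear combinations, pull-back, push-forward and cup product. It remains to treat the inverse of $\lambda=L^{d-2m}:U^\vee\to U$, where $U=H^{2d-2m}(X)$ and $U^\vee=H^{2m}(X)$. All degrees are even, so no sign arises from permuting factors.

Let $e_1,\dots,e_b$ be a basis of $U$, let $e_i^\vee$ be the dual basis and put $f_i=\lambda e_i^\vee$. The tensor $\delta=\sum e_i^\vee\otimes e_i$ is a K\"unneth component of the diagonal, so it is algebraic by \cite{KM}. Hence $\kappa=\sum e_i\otimes f_i$ is algebraic too. Let
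\[\mathrm{Alt}:(U\otimes U)^{\otimes b}\longrightarrow U^{\otimes b}\otimes U^{\otimes b}\]
send $\bigotimes(x_i\otimes y_i)$ to $(x_1\wedge\dots\wedge x_b)\otimes(y_1\wedge\dots\wedge y_b)$, where a wedge denotes the alternating sum over all permutations. This map is induced by an algebraic correspondence. Put
\[t=(e_1\wedge\dots\wedge e_b)\otimes(f_1\wedge\dots\wedge f_b)=\frac1{b!}\,\mathrm{Alt}(\kappa^{\otimes b}),\]
an algebraic class on $X^{2b}$.

For $y\in U$, Cramer's rule takes the form
\[(\mathrm{id}\otimes\mathrm{Alt})\bigl(\delta\otimes y\otimes\kappa^{\otimes(b-1)}\bigr)=(b-1)!\,\lambda^{-1}(y)\otimes t,\]
as one checks on $y=f_i$. So $y\mapsto\lambda^{-1}(y)\otimes t$ is induced by an algebraic correspondence. If $y\otimes t'$ is algebraic, then so is $\lambda^{-1}(y)\otimes t\otimes t'$.

It remains to see that $t$ is a denominator. We have
\[\langle t,t\rangle=(b!)^2\det\langle e_i,e_j\rangle\det\langle f_i,f_j\rangle=\bigl(b!\det\langle e_i,f_j\rangle\bigr)^2.\]
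Up to sign, $\det\langle e_i,f_j\rangle$ is the determinant of the endomorphism $w\lambda$ of $U^\vee$. By \eqref{eq:weyl} this endomorphism is a nonzero rational scalar on each Lefschetz component. Thus $\langle t,t\rangle$ is the square of a nonzero rational number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:motivated}]
We claim that the norm of a motivated class $v$ is never a negative rational number. Over $\Fpb$ this follows from Lemmas \ref{lem:algebraic} and \ref{lem:cramer} and from \eqref{eq:mult}.

Over another field, $v$ and its norm are built from finitely many varieties, morphisms, cycles and ample classes. Spread them out over a finitely generated $\Z[1/\ell]$-algebra, so that the varieties are smooth and projective and the classes relatively ample, and specialize to a closed point. Smooth proper base change respects all the operations of Definition \ref{def:motivated}, so the norm does not change. This proves the claim.

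Let $\mathcal N\subset\mathcal R$ be the set of all norms of motivated classes. It contains the squares of $\mathcal R$, which are the norms on a point, and it is stable under products by \eqref{eq:mult}. It is also stable under sums. Indeed, tensoring with monomials on powers of $\PP^1$ does not change norms and brings two classes to the same degree on varieties of the same dimension; one then takes the disjoint union.

By the claim $-1\notin\mathcal N$. So $\mathcal N$ is a proper cone of $\mathcal R$, and it is contained in a prime cone \cite[\S4.3]{BCR}. In other words there is a homomorphism $\chi$ from $\mathcal R$ to a real closed field which is nonnegative on $\mathcal N$.
\end{proof}

\begin{corollary}\label{cor:gram}
For motivated classes $v_1,\dots,v_r\in H^{2m}(X)$, the matrix $\chi(\langle v_i,v_j\rangle)$ is positive semidefinite.
\end{corollary}
\begin{proof}
Motivated classes form an $\mathcal R$-module. So the quadratic form with this matrix is nonnegative over $\chi(\mathcal R)$, hence over its fraction field. It can be diagonalized over that field.
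\end{proof}

\section{End of the proof}\label{sec:end}
We return to mixed characteristic and prove the first two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Fix relatively ample line bundles on $\mathcal X$ and $\mathcal X'$. The comparison between Betti cohomology tensored with $\Ql$ and the cohomology of the special fibre respects cup products and traces, and sends the class of a cycle to the class of its specialization. In particular it respects $w$ and the Hodge forms.

Twist the even Betti cohomology groups of $X$ and $X'$ to weight zero. Call a $\Q$-linear map between them \emph{admissible} if it is a morphism of Hodge structures and if its $\ell$-adic extension preserves the motivated classes of the special fibres. Algebraic correspondences and $w^{\pm1}$ are admissible, and so are composites and rational linear combinations of admissible maps.

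The adjoint $u^\dagger=\pm w^{-1}\circ{}^tu\circ w$ of $u$ for the Hodge forms is admissible. Morphisms of Hodge structures commute with the Weil operator $C$, so $u^\dagger$ is also the adjoint for the Euclidean inner products $\langle x,Cy\rangle$. Hence $u^\dagger u$ is semisimple with kernel $\ker u$. The orthogonal projector $\pi$ of $V$ onto $\ker u$ is therefore a rational polynomial in $u^\dagger u$, and it is admissible.

Write $q(x,y)=\int x\cdot q^\flat(y)$, where $q^\flat$ is an algebraic correspondence, and consider the admissible endomorphism
\[\varphi=(-1)^m\,\pi w^{-1}q^\flat\pi+(1-\pi).\]
The form $q'(x,y)=\langle x,\varphi y\rangle$ is the orthogonal sum of $q$ on $\ker u$ and of the Hodge form on $(\ker u)^\perp$. So it is a polarization of $V$, and $\varphi$ is self-adjoint and positive for the Euclidean inner product. It follows that $\Q[\varphi]$ is a product of totally real number fields in which $\varphi$ is totally positive. A totally positive element of a number field is a sum of squares, so $\varphi=\sum\varphi_i^2$ with $\varphi_i\in\Q[\varphi]$. The maps $\varphi_i$ and $\varphi^{-1}\in\Q[\varphi]$ are admissible, and
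\[q'(x,y)=\sum_i\langle\varphi_ix,\varphi_iy\rangle.\]

This identity holds on $V\otimes\Ql=H^{2m}(\mathcal X_{\bar k})$. By Corollary \ref{cor:gram}, the Gram matrices of $\chi\circ q'$ on motivated classes of the special fibre are positive semidefinite. For $\alpha$ as in the statement, $q'(\alpha,\alpha)=q(\alpha,\alpha)$ is an intersection number of algebraic cycles. It is rational, hence nonnegative. It vanishes if $\alpha$ is numerically trivial, because $q^\flat(\alpha)$ is algebraic.

Conversely, let $\beta$ be an algebraic class on $\mathcal X_{\bar k}$ of degree complementary to that of $\alpha$. The class $b=(-1)^m\varphi^{-1}w^{-1}\beta$ is motivated, and $q'(\alpha,b)=\int\alpha\beta\in\Q$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Bigl(\int\alpha\beta\Bigr)^2\leq q(\alpha,\alpha)\cdot\chi(q'(b,b)).
\end{equation}
So $q(\alpha,\alpha)=0$ implies that $\alpha$ is numerically trivial.
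\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:motive}]
Write $M$ as the image of a projector $\varepsilon$ on $\mathfrak h(\mathcal X)(m)$, with $\mathcal X$ smooth and projective over $\Oh$. After multiplying its components by projective spaces, we may assume that $\mathcal X$ has pure relative dimension. Apply Theorem \ref{thm:transfer} with $u=1-\varepsilon$. A nonzero element of $V_Z$ is represented by a cycle on $\mathcal X_k$ whose class $\alpha$ is fixed by $\varepsilon$ and is not numerically trivial. Hence $q_Z(\alpha)=q(\alpha,\alpha)>0$.
\end{proof}

\section{Geometric applications}\label{sec:applications}
We prove Theorem \ref{thm:fourfolds}, and then explain how the results of \cite{Anc} and \cite{AM} are recovered and extended.

\begin{proof}[Proof of Theorem \ref{thm:fourfolds}]
Fix an ample class $L$. By the Hodge index theorem, the classes $LD$ with $D$ a primitive divisor span a negative definite subspace of dimension $\rho_1-1$. This is the lower bound.

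For the upper bound, suppose that $\alpha_1,\dots,\alpha_\tau\in H^4(X)$ are algebraic classes with negative definite intersection matrix. Write $\alpha_i=x_i+Ly_i$, where $y_i$ is primitive of degree two and $x_i$ is the sum of the other two Lefschetz components. These classes are motivated. By \eqref{eq:weyl} we have $wx_i=x_i$ and $w(Ly_i)=-Ly_i$, so
\[\langle Ly_i,Ly_j\rangle=\langle x_i,x_j\rangle-\int_X\alpha_i\alpha_j.\]
By Corollary \ref{cor:gram}, the image of this matrix under $\chi$ is positive definite. Its determinant is therefore nonzero, and the $y_i$ are linearly independent over $\Ql$. They are Tate classes, because the Lefschetz decomposition commutes with the Galois action. But the primitive Tate classes of degree two form a space of dimension $\tau-1$, a contradiction.

Finally, the Tate conjecture for divisors says that $\tau=\rho_1$, and $s_++s_-=\rho_2$.
\end{proof}

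\begin{corollary}\label{cor:lefschetz}
Conjecture \ref{conj} holds for every variety satisfying the standard conjecture of Lefschetz type in $\ell$-adic cohomology. In particular it holds for all products of abelian varieties, surfaces and smooth complete intersections in projective space.
\end{corollary}
\begin{proof}
Under this hypothesis the inverse Lefschetz isomorphisms are algebraic correspondences. Let $\alpha$ be the class of a cycle as in Conjecture \ref{conj}. Then $y=(L^{d-2n+2})^{-1}L^{d-2n+1}\alpha$ is algebraic and numerically trivial. Replacing $\alpha$ by $\alpha-Ly$, we may assume that $\alpha$ is primitive in cohomology.

By \eqref{eq:string}, $\langle\alpha,\alpha\rangle$ is a positive rational multiple of $(-1)^n\alpha^2\cdot L^{d-2n}$. It is nonnegative by Theorem \ref{thm:motivated}. Choose an algebraic class $\beta$ with $\int\alpha\beta\neq0$. Corollary \ref{cor:gram}, applied to $\alpha$ and $w^{-1}\beta$ as in \eqref{eq:CS}, shows that $\langle\alpha,\alpha\rangle\neq0$.

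The standard conjecture of Lefschetz type is stable under products and is known for the varieties listed \cite{Kle68}.
\end{proof}

In \cite{Anc} and \cite{AM}, a computation of $p$-adic periods gives the Hasse invariant of $q_Z$ at $p$, and information on the signature follows. We can now argue in the opposite direction, in any rank and without complex multiplication. We write $\varepsilon_v$ for the Hasse invariant at a place $v$, as in \cite[IV.2]{Ser}.

\begin{corollary}
In Theorem \ref{thm:motive}, let $(V_B,q_B)$ be the Betti realization, with Hodge numbers $h^{i,-i}$. Suppose that $k$ has characteristic $p>0$ and that $\dim V_Z=\dim V_B$. Then $q_Z$ is, up to isometry, the unique positive definite rational form isometric to $q_B$ over $\Ql$ for all $\ell\neq p$. Moreover
\[\varepsilon_p(q_Z)=(-1)^s\,\varepsilon_p(q_B),\qquad s=\sum_{i>0,\ i\text{ odd}}h^{i,-i}.\]
\end{corollary}
\begin{proof}
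Cycles which are numerically independent have linearly independent $\ell$-adic classes. So cycles representing a basis of $V_Z$ give a basis of $V_B\otimes\Ql$, and $q_Z\otimes\Ql\cong q_B\otimes\Ql$ for all $\ell\neq p$. The form $q_Z$ is positive definite by Theorem \ref{thm:motive}, while $q_B$ has $2s$ negative squares. Thus $\varepsilon_\infty(q_Z)=1$ and $\varepsilon_\infty(q_B)=(-1)^s$, and the product formula gives the relation at $p$.

The discriminant of a rational form is determined by its images at the primes $\ell\neq p$. So all local invariants of $q_Z$ are determined, and uniqueness follows from the Hasse--Minkowski theorem \cite[IV.3]{Ser}.
\end{proof}

\end{document}
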